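\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\vol}{vol}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\title[Simultaneously insoluble quartic Thue equations]{Locally soluble quartic Thue equations are simultaneously insoluble in the optimal range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the classes of integral binary quartic forms that locally everywhere represent a given integer and whose invariants $I$ and $J$ have height less than $X$. We show that $100\%$ of them represent no nonzero integer of absolute value at most $m$ if and only if $m=o(X^{1/6})$, and we find the limiting proportion at the threshold. This follows from an unconditional formula, with a power-saving error term uniform in $m$, for the number of classes that represent such an integer.
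\end{abstract}

\maketitle

\section{Introduction}

Fix a nonzero integer $h$. This paper concerns the quartic Thue equations
\begin{equation}\label{thue}
F(x,y)=h,
\end{equation}
where
$$F(x,y)=a_0x^4+a_1x^3y+a_2x^2y^2+a_3xy^3+a_4y^4\in\Z[x,y]$$
is irreducible. We determine how large $|h|$ must be before a typical form $F$ gives even one soluble equation \eqref{thue}.

For a $2\times2$ matrix $g$ put $F^g(v)=F(gv)$. By a \emph{class} we mean a $\GL_2(\Z)$-orbit of irreducible integral quartic forms. The invariants
\begin{align*}
I&=a_2^2-3a_1a_3+12a_0a_4,\\
J&=2a_2^3-9a_1a_2a_3+27a_1^2a_4-72a_0a_2a_4+27a_0a_3^2
\end{align*}
give the discriminant $D=(4I^3-J^2)/27$ and the height $\cH(F)=\max\{|I|^3,J^2/4\}$. Bhargava and Shankar \cite{BS} showed that the number of classes with $\cH<X$ is asymptotic to a constant times $X^{5/6}$.

A form is \emph{maximal} if it is not $F_1^g$ for an integral form $F_1$ and an integral matrix $g$ with $|\det g|>1$. Let $\cL_h(X)$ be the set of classes of maximal forms with $\cH(F)<X$ for which \eqref{thue} is soluble over $\R$ and over every $\Z_p$. Akhtari \cite{A} proved that, for fixed $h$, a positive proportion of these classes do not represent $h$ over $\Z$. The conjectured proportion is $100\%$. Put
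$$\fm(F)=\min\{|F(v)|: v\in\Z^2,\ v\ne0\}.$$
If $\fm(F)>m$, then all the equations $F(x,y)=h'$ with $0<|h'|\le m$ are insoluble, so each one that is locally soluble violates the integral Hasse principle. Our main theorem gives the exact range of $m$ in which this is typical.

\begin{thm}\label{main}
There is a continuous nondecreasing function $\Psi:[0,\infty)\to[0,1]$, with $\Psi(u)\asymp\sqrt u$ for $u\le1$ and $\Psi(u)=1$ for large $u$, such that for every nonzero integer $h$,
$$\frac{\#\{F\in\cL_h(X):\fm(F)\le m\}}{\#\cL_h(X)}=\Psi\Big(\frac m{X^{1/6}}\Big)+o(1)$$
as $X\to\infty$, uniformly in $m>0$. In particular, $100\%$ of the classes in $\cL_h(X)$ represent no nonzero integer of absolute value at most $m=m(X)$ if and only if $m=o(X^{1/6})$.
\end{thm}

Without the local conditions we obtain a power saving.

\begin{thm}\label{count}
Let $N(X;m)$ be the number of classes with $\cH(F)<X$ and $\fm(F)\le m$. Uniformly for $X\ge1$ and $m>0$,
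$$N(X;m)=\Phi\Big(\frac m{X^{1/6}}\Big)X^{5/6}+O_\eps(X^{4/5+\eps}).$$
Here $\Phi$ is the continuous function defined in \eqref{Phi}. For $0<u\le1$ it satisfies $\Phi(u)=c\sqrt u+O(u^2\log(2/u))$, where
$$c=8\vol\{(b_2,b_3,b_4)\in\R^3:\cH(x^4+b_2x^2y^2+b_3xy^3+b_4y^4)<1\}.$$
Hence, for fixed $\delta>0$,
$$N(X;m)\sim c\,X^{3/4}m^{1/2}\qquad\text{if }X^{1/10+\delta}\le m=o(X^{1/6}).$$
\end{thm}

The integer $h$ in the local conditions may also grow almost to the threshold.

\begin{thm}\label{uniform}
Let $\delta,\eps>0$ and let $X$ be large. Uniformly for $0<|h|\le X^{1/6-\delta}$, we have $\#\cL_h(X)\gg_{\delta,\eps}X^{5/6-\eps}$, and the proportion of $\cL_h(X)$ that represents $h$ over $\Z$ is $O_{\delta,\eps}(X^{-1/30+\eps})$.
\end{thm}

The first results on a positive proportion of failures are due to Akhtari and Bhargava \cite{AB}, for forms ordered by na\"ive height and for cubic forms ordered by discriminant. Bengoechea \cite{Ben} refined their construction, and that of \cite{A}, to obtain a positive proportion of forms failing for all $1\le h\le m$ at once, with $m$ fixed. Our proof of Theorem \ref{main} applies unchanged when local solubility is imposed for finitely many positive $h$. For quartic forms ordered by $\cH$, it therefore raises her proportion to $100\%$ of the locally soluble classes. For the na\"ive height, Faye \cite{Fa} proved the $100\%$ conjecture on average over $h$, and showed that solutions below a certain power of the height are rare.

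We expect $N(X;m)\asymp X^{3/4}m^{1/2}$ throughout $1\le m\le X^{1/6}$. We do not prove this for $m\le X^{1/10}$, where Theorem \ref{count} gives only the bound $O(X^{4/5+\eps})$. A proof of Vojta's conjecture has recently been announced (see \cite{JOP}). Nothing here depends on it.

The main difficulty is that a solution may be exponentially large in terms of $F$. We place the forms in pencils $F_t$ and construct a polynomial that is very small along a real root of $F_t$, for $t$ in a short interval. This step is modelled on Heath-Brown's approximate determinant method \cite{HB}, and is related to the Thue--Siegel constructions of Bombieri \cite{Bo} and Chudnovsky \cite{Ch}. For the largest solutions we also differentiate the polynomial along the projective motion that follows three roots of $F_t$. This motion solves a Riccati equation, a tool used by Osgood \cite{Os} and Schmidt \cite{Sch} over function fields.

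Section \ref{cited} lists the results we quote, and Section \ref{red} sets up the reduction theory. Sections \ref{moderate} and \ref{large} show that few forms take a small value at a long vector. Local solubility is treated in Section \ref{local}, and the three theorems are proved in Section \ref{end}.

\section{Some Diophantine Estimates}\label{cited}

We state four known results in the weakened forms that we need. Write $V_\R$ and $V_\Z$ for the real and the integral binary quartic forms.

\begin{prop}[Bugeaud--Gy\H ory \cite{BG}]\label{baker}
There is an absolute constant $C$ with the following property. If $F\in V_\Z$ is irreducible with coefficients bounded by $H\ge3$, and $x,y$ are integers with $0<|F(x,y)|\le H$, then $\log\max(|x|,|y|)\le H^C$.
\end{prop}

\begin{prop}[Bombieri--Pila \cite{BP}]\label{bp}
An absolutely irreducible plane curve of degree $d\ge2$ has $O_{d,\eps}(H^{1/d+\eps})$ integer points with coordinates bounded by $H\ge1$.
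\end{prop}

\begin{prop}[Walkowiak \cite{W}]\label{hit}
Let $P\in\Z[t,z]$ be irreducible, of total degree at most $d$ and positive degree in $z$, with coefficients bounded by $H$. For $Y\ge1$, there are $O_{d,\eps}((HY)^\eps Y^{1/2})$ integers $|t|\le Y$ at which $P(t,z)$ is reducible over $\Q$ or drops in degree.
\end{prop}

Call $F\in V_\Z$ \emph{degenerate at $p$} if modulo $p$ it is a constant, possibly zero, times a square. Such forms reduce into the subscheme $D=\partial D/\partial a_4=0$, which has codimension two. Ekedahl's sieve therefore applies.

\begin{prop}[{\cite{Ek}, \cite[Theorem 3.3]{Bh}}]\label{sieve}
Let $\mathcal C\subset V_\R$ be a box and let $Z,M\ge2$. The number of $F\in Z\mathcal C\cap V_\Z$ that are degenerate at some prime $p>M$ is $O_{\mathcal C}(Z^5/M+Z^4\log Z)$.
\end{prop}

\section{Reduction of Quartic Forms of Bounded Height}\label{red}

Throughout the paper,
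$$Z=X^{1/6},\qquad\Gamma=\GL_2(\Z)/\{\pm1\}.$$
Thus there are about $Z^5$ classes, and the error term we want is $Z^{24/5+\eps}$.

A real form with $D\ne0$ has one of four \emph{types}: four real roots, two real roots, positive definite, or negative definite. Let $\mathcal G$ be the group of real $2\times2$ matrices of determinant $\pm1$. By \cite[\S2.1]{BS}, there is a bounded semialgebraic set $\mathcal R$ of forms of height $1$ such that every $F$ with $D\neq0$ equals $rf^g$ for a unique $r>0$, a unique $f\in\mathcal R$, and some $g\in\mathcal G$. The stabilizer of $f$ in $\mathcal G$ has order $2n_F$, where $n_F=2$ for the second type and $n_F=4$ for the others.

Take the usual semialgebraic fundamental domain $\mathcal F$ for $\mathcal G/\GL_2(\Z)$. Its elements have the shape
$$g=k\begin{pmatrix}\sigma^{-1}&0\\0&\sigma\end{pmatrix}\begin{pmatrix}1&\nu\\0&1\end{pmatrix},\qquad k\in\mathrm{SO}_2(\R),\quad|\nu|\le\tfrac12,\quad\sigma>\tfrac12.$$
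The letter $s$ will always denote one of $1,2,4,8,\dots$. Define
$$w_s(F)=n_F^{-1}\#\{g\in\mathcal F:F=rf^g,\ s/2<\sigma\le s\},\qquad w=\sum_sw_s,$$
and put $w_s(F)=0$ if $D=0$. The functions $w_s$ are invariant under positive scaling, and are semialgebraic of complexity bounded independently of $s$. By construction,
\begin{equation}\label{unity}
\sum_{\gamma\in\Gamma}w(F^\gamma)=1\qquad(D\ne0).
\end{equation}
Summing $w$ over a class therefore gives the reciprocal of the order of its stabilizer in $\Gamma$. By \cite[Lemma 2.4]{BS}, only $O(Z^{9/2+\eps})$ classes of height less than $X$ have a nontrivial stabilizer. Up to this error, we may count classes by counting forms with weight $w$.

For a large absolute constant $C_0\ge1$, put
$$\cB(s)=\{F\in V_\R:|a_i|\le C_0Zs^{2i-4}\ (0\le i\le4)\},\qquad\|(x,y)\|_s=\max(|x|/s,\,s|y|).$$
So $\cB(s)$ consists of the forms whose coefficients in the variables $x/s$ and $sy$ are at most $C_0Z$.

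Suppose that $\cH(F)<X$ and $w_s(F)>0$. Since $r<Z$ and $\mathcal R$ is bounded, all the \emph{translates}
$$F(x+jy,y),\qquad 0\le j<s^2,$$
lie in $\cB(s)$. In particular $|F(1,0)|\le C_0Z$. These substitutions change $\|\cdot\|_s$ by a factor of at most $2$.

\begin{lemma}\label{avg}
Let $\cE$ be a set of forms with $\cH<X$ and $w_s>0$. If $\cE'\subset\cB(s)$ contains all their translates, then
$$\sum_{F\in\cE\cap V_\Z}w_s(F)\le s^{-2}\#(\cE'\cap V_\Z),\qquad\int_\cE w_s\le s^{-2}\vol\cE',$$
the second inequality being for measurable sets. In particular, the sum of $w_s$ over irreducible integral forms with $\cH<X$, and its integral over $\cH<X$, are both $O(Z^5s^{-2})$.
\end{lemma}

\begin{proof}
By \eqref{unity}, $\sum_jw_s(F'(x-jy,y))\le1$ for each $F'\in\cE'$. Sum or integrate this over $F'$. For the last assertion, $\cB(s)$ has volume $O(Z^5)$ and contains $O(Z^5)$ integral forms with $a_0\ne0$.
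\end{proof}

\section{Quartic Forms with a Solution of Moderate Size}\label{moderate}

\textbf{Definition.} A \emph{solution} of $F\in V_\R$ is a primitive vector $v\in\Z^2$ with $|F(v)|\le C_0Z$.

\smallskip
For $T\ge1$ there are $O(T^2)$ primitive vectors with $\|v\|_s\le2T$, because only two of them have $y=0$. The factorization in the next proof is also used in \cite[Lemma 3.2]{Fa}.

\begin{lemma}\label{small}
Let $T\ge1$.
\begin{enumerate}
\item The forms in $\cB(s)$ having a solution with $\|v\|_s\ge T$ have volume $O(Z^5/T^2)$.
\item There are $O(Z^5/T^2+Z^4s^4)$ integral forms in $\cB(s)$ having a solution with $T\le\|v\|_s\le Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider one dyadic range $T\le\|v\|_s<2T$. Each $v$ confines $F$ to a slab of volume $O(Z^5/T^4)$ in $\cB(s)$. Summing over $v$ and over the ranges gives (1).

For (2), fix $v=(x_0,y_0)$ and one of the $O(Z)$ possible values $F(v)$. Two forms taking this value differ by $(y_0x-x_0y)E(x,y)$, where $E$ is a cubic form, integral by Gauss's lemma. In the variables $x/s$ and $sy$, the linear factor has a coefficient of size at least $T$. Hence the coefficient of $x^{3-i}y^i$ in $E$ is $O(Zs^{2i-3}/T)$. Since $T\le Z$, the range contributes
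$$\ll T^2Z\prod_{i=0}^3\Big(1+\frac ZTs^{2i-3}\Big)\ll\frac{Z^5}{T^2}+\frac{Z^4s^4}T.$$
Now sum over the ranges.
\end{proof}

\section{Quartic Forms with a Large Solution}\label{large}

This section proves the following estimate. We fix $0<\eps<1/20$ and assume that $Z$ is large in terms of $\eps$.

\begin{prop}\label{key}
If $s\le Z^{1/10}$, there are $O_\eps(Z^{24/5+\eps}s^2)$ irreducible integral forms in $\cB(s)$ having a solution with $\|v\|_s\ge Z$.
\end{prop}

\subsection{Pencils of Quartic Forms}\label{pencil}

Write $\|v\|=\|v\|_s$ and put
$$G=x^4+s^8y^4,\qquad R_0=Zs^{-4}.$$
The form $G$ is definite and irreducible, and $J(G)=0$. Every integral form in $\cB(s)$ can be written as
$$F_t=F_0+tG,\qquad t=a_0,\quad|t|\le C_0R_0,$$
where $F_0$ is one of $O(Z^5/R_0)$ integral forms with leading coefficient zero. Only $O(Z^4s^4)$ integral forms in $\cB(s)$ have $J=0$. We may therefore fix a pencil on which $J(F_t)$ is not identically zero. Then $F_0\ne0$, so $F_0$ and $G$ have no common root.

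Let $\Sigma\subset\C$ consist of $0$ and the roots of the sextic polynomial $D(F_t)$. Discard the $O(R_0Z^{-1/5})$ integers $t$ within $R_0Z^{-1/5}$ of $\Sigma$. Divide the others into $O(\log Z)$ sets on which $R\le\operatorname{dist}(t,\Sigma)<2R$, where
\begin{equation}\label{R}
Z^{2/5}\le R_0Z^{-1/5}\le R\le C_0R_0.
\end{equation}
For $1\le Y\le R^{2/5}$, each set is covered by $O(R/Y)$ intervals $[t_0,t_0+Y]$ with $t_0$ in that set. Fix one such interval, and write $\tau=t-t_0$.

The roots $\theta_1(t),\dots,\theta_4(t)$ of $F_t(x,1)$ are holomorphic and distinct on $|\tau|<R$. On $|\tau|\le R/2$ we have $|t|\ge1$ and $|D(F_t)|\ge1$, so
\begin{equation}\label{poly}
|\theta_i(t)|\le Z^{O(1)},\qquad|\theta_i(t)-\theta_j(t)|\ge Z^{-O(1)}\quad(i\ne j),
\end{equation}
with absolute implied constants.

We also need coordinates in which the roots are bounded. The functions $\theta_i/s^2$ omit the four roots of $z^4+1$. By Montel's theorem, there is an absolute $c_1\in(0,1/2)$ such that on the disc
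$$|\tau|\le\rho:=c_1R$$
each of them stays within spherical distance $1/10$ of its value at $t_0$. Among five equally spaced points of $\mathbb P^1(\R)$, one has distance at least $\pi/5$ from all four of these values. Rotate this point to infinity. We obtain real coordinates $(\xi_1,\xi_2)$, a rotation of $(x/s,sy)$, in which the roots $\xi_1/\xi_2=\zeta_i(t)$ of $F_t$ are holomorphic and $O(1)$ on $|\tau|\le\rho$.

Let $t\in[t_0,t_0+Y]$, and let $v=(x,y)$ be a solution of $F_t$ with $\|v\|\ge Z$. Then $v$ is an exact zero of $F_{t'}$, where
$$t'=t-F_t(v)/G(v),\qquad|t'-t|\le C_0R_0\|v\|^{-4}.$$
Hence $x/y=\theta_i(t')$ for some $i$, and we say that $v$ is \emph{attached} to $\theta_i$. This branch is real at $t'$. Since the roots are distinct, it is real for all real $\tau$ in the disc. By Cauchy's estimate for the derivative, \eqref{R} and \eqref{poly},
\begin{equation}\label{close}
|\xi_1-\zeta_i(t)\xi_2|\ll Z^{1/5}\|v\|^{-3},\qquad|x-\theta_i(t)y|\le Z^{O(1)}\|v\|^{-3}.
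\end{equation}
After relabelling, it suffices to treat solutions attached to a real branch $\theta_1$.

\subsection{An Auxiliary Polynomial}

\begin{lemma}\label{aux}
Let $q,L>0$, $\beta_1,\dots,\beta_n\in\R$, $1\le Y<\rho/2$ and $g\in\SL_n(\R)$. Let $M(\tau)$ be an $n\times n$ matrix of holomorphic functions on $|\tau|\le\rho$, real for real $\tau$ and bounded by $M_0\ge1$. Put
$$A=\Big\lfloor\frac{qL}{\log\rho}\Big\rfloor,\qquad E=\frac{\log\big(8nM_0(A+1)\rho\big)}L,$$
and suppose that
\begin{equation}\label{cond}
\frac1n\sum_{j=1}^n(q-\beta_j+E)^2<q^2\Big(1-\frac{\log2Y}{\log\rho}\Big).
\end{equation}
Then there is a nonzero $P\in\Z[\tau]^n$ of degree at most $A$ such that the coefficients of $gP$ are bounded by $2e^{qL}$, and the components $\varphi_j$ of $MgP$ satisfy
$$|\varphi_j(\tau)|\le e^{\beta_jL}\qquad(|\tau|\le Y).$$
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the set of $P\in\R[\tau]^n$ of degree at most $A$ for which each coefficient of $\tau^k$ in $gP$ is bounded by $e^{qL}\rho^{-k}$. Then
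$$\log\vol\mathcal K\ge n\sum_{k=0}^A(qL-k\log\rho)\ge\frac{nq^2L^2}{2\log\rho}.$$
Put $U=nM_0(A+1)$ and $\ell=\log(\rho/2Y)$. For $P\in\mathcal K$ write $\varphi_j=\sum_k\varphi_{jk}\tau^k$. The numbers $x_{jk}=\varphi_{jk}(2Y)^ke^{-\beta_jL}$ are real and linear in $P$. Cauchy's inequality gives
$$|x_{jk}|\le r_{jk}:=Ue^{(q-\beta_j)L-k\ell}.$$
Whenever $r_{jk}>1/4$, cut $[-r_{jk},r_{jk}]$ into at most $8r_{jk}$ intervals of length at most $1/2$. This partitions $\mathcal K$ into cells. Since $\sum_{k\ge0}\max(a-k\ell,0)\le\max(a+\ell,0)^2/2\ell$, the logarithm of the number of cells is at most
$$\frac{L^2}{2\ell}\sum_j(q-\beta_j+E)^2.$$
By \eqref{cond}, some cell has volume greater than $1$. It contains two points whose difference $P$ is integral and nonzero. For this $P$ we have $|x_{jk}|\le1/2$ for all $j$ and $k$. Summing the Taylor series finishes the proof.
\end{proof}

In both applications we use that the numbers $b/B$, $0\le b\le B$, have mean $1/2$ and variance $(B+2)/12B$.

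\subsection{Solutions of Polynomial Size}

\begin{lemma}\label{mid}
Let $C_1\ge1$, $Y=R^{2/5}$ and $Z\le T\le Z^{C_1}$. There are $O_{C_1,\eps}(Z^{1/5+\eps})$ integers $t\in[t_0,t_0+Y]$ for which $F_t$ has a solution attached to $\theta_1$ with $T\le\|v\|<2T$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $C_1$, and we may take $Z$ large in terms of $C_1$. Let $B=10^4$. A polynomial $P(\tau;x,y)$, homogeneous of degree $B$ in $x,y$, has an expansion
$$P=\sum_{b=0}^B\varphi_b(\tau)\,(\xi_1-\zeta_1(t)\xi_2)^b\,\xi_2^{B-b}.$$
The map from its coefficient vector to $(\varphi_b)$ has the shape $M(\tau)g$ of Lemma \ref{aux}. Here $g$ is induced by the unimodular change from $(x,y)$ to $(\xi_1,\xi_2)$, and $M_0=O(1)$. Take
$$L=B\log T,\qquad q=\frac94,\qquad\beta_b=\frac{19b}{5B}-1.001.$$
Then $A=O(1)$ and $E\le10^{-4}+o(1)$. The $\beta_b$ have mean $0.899$ and variance less than $1.2036$, so the left side of \eqref{cond} is less than $3.03$. The right side is $3.0375+o(1)$. We obtain a nonzero integral $P$ of bounded degree with coefficients at most $Z^{O(1)}$.

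At a solution of the stated kind, \eqref{close} gives $|\xi_1-\zeta_1(t)\xi_2|\ll T^{1-19/5}$. Also $|\xi_2|\ll T$. Hence $|P(\tau;v)|\ll T^{-B/1000}$, and the integer $P(\tau;v)$ is zero.

The irreducible factors of $P$ in $\Z[\tau,x,y]$ are homogeneous in $x,y$ and have coefficients at most $Z^{O(1)}$. We count the $t$ that arise from one factor, of degree $d$ in $x,y$. If $d=0$, there are $O(1)$ of them. If $d\ge2$, there are $O(Y^{1/2}Z^\eps)$ by Proposition \ref{hit}, since $y\ne0$. This is acceptable because $Y^{1/2}\ll Z^{1/5}$.

If $d=1$, the factor is $p_2(\tau)x-p_1(\tau)y$ with $p_1,p_2$ coprime. Let $d'$ be the larger of their degrees. If $d'=0$, then $\pm v$ is fixed. As $G(v)\ge Z^4$, at most one integer $t$ has $|F_t(v)|\le C_0Z$.

Suppose $d'\ge1$. Since $v$ is primitive, $(p_1(\tau),p_2(\tau))=kv$ for an integer $k$. This integer divides the resultant of $p_1$ and $p_2$, which is nonzero and at most $Z^{O(1)}$. So there are $O(Z^{\eps/2})$ choices for $k$. For each of them, the integer point $(\tau,h')=(\tau,F_t(v))$ has coordinates $O(Z)$ and lies on the curve
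$$k^4h'=F_{t_0}(p_1(\tau),p_2(\tau))+\tau\,G(p_1(\tau),p_2(\tau)).$$
Because $G$ is definite, the right side has degree exactly $4d'+1\ge5$. The curve is a graph, hence absolutely irreducible. Proposition \ref{bp} gives $O(Z^{1/5+\eps/2})$ points.
\end{proof}

\subsection{Solutions of Arbitrary Size}

When $T$ is very large, the degree of the auxiliary polynomial in $\tau$ exceeds the length of the interval, and its vanishing at the solutions gives no information. We will make it vanish to high order.

\begin{lemma}\label{huge}
There is a constant $C_1=C_1(\eps)$ with the following property. Let $Y=R^{1/5-3\eps}$ and $T\ge Z^{C_1}$. There are $O_\eps(1)$ integers $t\in[t_0,t_0+Y]$ for which $F_t$ is irreducible and has a solution attached to $\theta_1$ with $T\le\|v\|<T^{1+\eps}$.
\end{lemma}

\begin{proof}
Implied constants in exponents of $Z$ are absolute in this proof. The functions $\alpha_j=t\theta_j$ are the roots of
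$$f(t,\alpha)=t^{-1}F_t(\alpha,t)\in\Z[t,\alpha],$$
which is monic in $\alpha$ and has discriminant $\Delta(t)=t^6D(F_t)$. Put $B=\lceil1/\eps\rceil$.

\smallskip\noindent\emph{Step 1: the auxiliary polynomial.}
We seek $P\in\Z[\tau,\alpha,x,y]$ of degree at most $3$ in $\alpha$ and homogeneous of degree $B$ in $x,y$. Write
$$P_j(t;x,y):=P(\tau,\alpha_j(t),x,y)=\sum_{b=0}^B\varphi_{jb}(\tau)\,(x-\theta_1(t)y)^b\,y^{B-b}.$$
Apply Lemma \ref{aux} to the $n=4(B+1)$ functions $\varphi_{jb}$, with $g=1$, with $2Y$ in place of $Y$, and with
$$L=B\log T,\quad q=\frac52,\quad\beta_{1b}=\frac12-2\eps,\quad\beta_{jb}=\frac{4b}B-\frac32-2\eps\ \ (j\ne1).$$
If $\alpha_j,\alpha_{j'}$ are complex conjugate branches, we use $\varphi_{jb}+\varphi_{j'b}$ and $(\varphi_{jb}-\varphi_{j'b})/\sqrt{-1}$ instead, so that the matrix is real. Bounds for these two functions imply the same bounds for $\varphi_{jb}$ and $\varphi_{j'b}$.

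By \eqref{poly} we may take $M_0=Z^{O(B)}$, and by \eqref{R} we have $A\le7L/\log Z$. Thus $E\le\eps/2$ if $C_1$ is large. The $\beta_{jb}$ have mean $1/2-2\eps$ and variance $1+2/B$. The left side of \eqref{cond} is therefore at most $(2+5\eps/2)^2+1+2\eps<5+13\eps$. The right side is $5+75\eps/4+o(1)$. We obtain $P\ne0$, of degree at most $A$ in $\tau$, with
\begin{equation}\label{phib}
|\varphi_{jb}(\tau)|\le T^{B\beta_{jb}}\qquad(|\tau|\le2Y).
\end{equation}

\smallskip\noindent\emph{Step 2: vanishing to high order.}
For each $j$, order the other three indices as $a,b,c$, and form the column vectors
$$\mathbf e_a=(\alpha_b-\alpha_c)\binom{\alpha_a}t,\quad\mathbf e_b=(\alpha_c-\alpha_a)\binom{\alpha_b}t,\quad\mathbf e_c=(\alpha_a-\alpha_b)\binom{\alpha_c}t.$$
Their sum is zero. Let $\Pi_j(t)$ be the matrix with columns $\mathbf e_a,\mathbf e_b$. Its determinant is $t(\alpha_a-\alpha_b)(\alpha_b-\alpha_c)(\alpha_c-\alpha_a)$.

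Let $t_1$ be one of the integers to be counted, with solution $v=(x,y)$. Define
$$v_j(t)=\Pi_j(t)\Pi_j(t_1)^{-1}v,\qquad\psi_j(t)=P_j(t;v_j(t))=\sum_{k\ge0}\psi_{jk}(t-t_1)^k.$$
The matrix $\Pi_j(t)\Pi_j(t_1)^{-1}$ sends $\mathbf e_i(t_1)$ to $\mathbf e_i(t)$ for all three $i\ne j$. In particular, it does not depend on the ordering of $a,b,c$.

On $|t-t_1|\le1$ the entries of this matrix are at most $Z^{O(1)}$, so the coordinates of $v_j(t)$ are at most $Z^{O(1)}T^{1+\eps}$. Write
\begin{equation}\label{split}
v=y\binom{\theta_1(t_1)}1+(x-\theta_1(t_1)y)\binom10.
\end{equation}
If $j\ne1$, the first summand is sent to a multiple of $(\theta_1(t),1)$. By \eqref{close}, the linear form $x-\theta_1(t)y$ is then at most $Z^{O(1)}T^{-3}$ at $v_j(t)$. From \eqref{phib} we get, on $|t-t_1|\le1$,
$$|\psi_1|\le Z^{O(B)}T^{B(3/2-\eps)},\qquad|\psi_j|\le Z^{O(B)}T^{B(-1/2-\eps)}\quad(j\ne1).$$
By Cauchy's inequality, for every $k$,
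\begin{equation}\label{norm}
|\psi_{1k}\psi_{2k}\psi_{3k}\psi_{4k}|\le Z^{O(B)}T^{-4\eps B}.
\end{equation}

Next we bound the denominators. Let $\mathcal O$ be the ring of integers of the splitting field of $F_{t_1}$, and put $\Delta_1=\Delta(t_1)$. This is a nonzero integer of size at most $Z^{O(1)}$. We claim that
$$\alpha_i(t_1+\Delta_1^2u)\in\mathcal O[[u]].$$
Indeed, $d_i=\partial_\alpha f(t_1,\alpha_i(t_1))$ divides $\Delta_1$ in $\mathcal O$. So $d_i^{-2}f(t_1+\Delta_1^2u,\alpha_i(t_1)+d_i\eta)$ lies in $\mathcal O[u,\eta]$ and is congruent to $\eta$ modulo $(u,\eta^2)$. The formal implicit function theorem proves the claim. Since $\det\Pi_j(t_1)$ divides $t_1\Delta_1$, it follows that
$$(t_1\Delta_1)^B\Delta_1^{2k}\,\psi_{jk}\in\mathcal O.$$

The Galois group of $F_{t_1}$ acts on Taylor coefficients at $t_1$. It permutes the series $\alpha_j$, and permutes the series $\psi_j$ in the same way. Hence the product in \eqref{norm} is rational, with denominator at most $Z^{O(B+k)}$. It vanishes when $C_2(B+k)\log Z<4\eps L$, for a suitable absolute constant $C_2$. The Galois group is transitive, so in that case all four factors vanish. Taking $C_1\ge3C_2/\eps$, we conclude that every $\psi_j$ vanishes at $t_1$ to order at least
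$$K=\Big\lceil\frac{\eps L}{C_2\log Z}\Big\rceil,\qquad\text{where }K\ge3B\text{ and }K\gg\eps A.$$

\smallskip\noindent\emph{Step 3: a Wronskian.}
The $\alpha_j$ are distinct and $P\ne0$, so some $P_j$ is not identically zero. Fix such a $j$, and for $U=(U_1,U_2)\in\C^2$ put
$$\Theta(t;U)=P_j(t;\Pi_j(t)U)=\sum_{b=0}^B\chi_b(t)U_1^bU_2^{B-b}.$$
The $\chi_b$ do not depend on $t_1$ and are not all zero. They are polynomials in $t,\alpha_1,\dots,\alpha_4$ of total degree $O(A+B)$. Let $W\ne0$ be the Wronskian of a basis of their $\C$-span, which has dimension at most $B+1$.

Each $\Delta\alpha_i'$ is a polynomial of bounded degree in $t,\alpha_1,\dots,\alpha_4$. Hence $\Delta^{(B+1)^2}W$ is such a polynomial of degree $O(B(A+B))$. Its norm from $\C(t,\alpha_1,\dots,\alpha_4)$ to $\C(t)$ is a nonzero polynomial in $t$. This norm has degree $O(B(A+B))$, because $\alpha_i=O(|t|)$ as $t\to\infty$. All the conjugates are holomorphic on $|\tau|\le\rho$. So $W$ has $O(B(A+B))$ zeros there, counted with multiplicity.

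For $t_1,v$ as above, put $U=\Pi_j(t_1)^{-1}v$. Then $\psi_j=\Theta(\,\cdot\,;U)$ lies in the span of the $\chi_b$. If $\psi_j\ne0$, then $W$ vanishes at $t_1$ to order at least $K-B\ge K/2$. The number of such $t_1$ is $O(B(A+B)/K)=O_\eps(1)$.

\smallskip\noindent\emph{Step 4: the case $\psi_j=0$.}
Choose $t^*$ so that the binary form $\Theta(t^*;\,\cdot\,)$ is nonzero. If $\psi_j=0$, then $U$ is a zero of this form. Hence $U_1/U_2$ takes at most $B$ values; note that $U_2\ne0$ because $F_{t_1}(v)\ne0$. Each value that occurs is algebraic of degree at most $24$. Let $\Omega$ be the set of all their conjugates, so that $\#\Omega\le24B$.

Apply to $U$ an automorphism taking $\alpha_j(t_1)$ to $\alpha_1(t_1)$. The result is $\Pi^{-1}v$, where $\Pi$ is the matrix $\Pi_1(t_1)$ for some ordering of $2,3,4$. On $\mathbb P^1$, the map $\Pi^{-1}$ sends the roots $\theta_2,\theta_3,\theta_4$ of $F_{t_1}$ to $0,1,\infty$ in some order. It sends $\theta_1$ to a cross-ratio $\lambda$ of the four roots. By \eqref{poly}, the numbers $|\lambda|^{\pm1}$ and $|\lambda-1|^{-1}$ are at most $Z^{O(1)}$. Also $|y|\ge Z^{-O(1)}T$. Thus \eqref{close} and \eqref{split} show that $\lambda$ is within $Z^{O(1)}T^{-4}$ of an element of $\Omega$. It follows that
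$$\frac{I(F_{t_1})^3}{D(F_{t_1})}=\frac{(\lambda^2-\lambda+1)^3}{\lambda^2(\lambda-1)^2}$$
is within $Z^{O(1)}T^{-4}$ of one of at most $24B$ fixed numbers. The left side is rational with denominator $O(Z^6)$. For large $C_1$ it therefore takes at most $24B$ values.

Finally, $I^3/D=27/4+J^2/4D$ is a rational function of $t$ of degree at most $6$. It tends to $27/4$ at infinity because $J(G)=0$. It is not constant, because $J(F_t)$ is not identically zero. This leaves at most $144B$ values of $t_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Take $C_1$ from Lemma \ref{huge}. By Proposition \ref{baker}, every solution of an irreducible integral form in $\cB(s)$ has $\log\|v\|\le Z^{O(1)}$. So $O_\eps(\log Z)$ ranges of the kinds in Lemmas \ref{mid} and \ref{huge} cover all solutions with $\|v\|\ge Z$. Sum over these ranges, the branches, the intervals and $R$, and add the discarded values of $t$. Each pencil contributes
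$$\ll_\eps R_0Z^{-1/5}+(\log Z)^2\big(R_0^{3/5}Z^{1/5+\eps}+R_0^{4/5+3\eps}\big)\ll_\eps R_0^{3/5}Z^{1/5+4\eps}.$$
There are $O(Z^5/R_0)$ pencils, which gives $O_\eps(Z^{24/5+4\eps}s^{8/5})$ forms. Since $\eps$ is arbitrary, the proposition follows.
\end{proof}

\section{Local Solubility}\label{local}

Call $F$ \emph{maximal at $p$} if it is not $F_1^g$ with $F_1$ and $g$ integral and $|\det g|=p$. A form is maximal exactly when it is maximal at every prime. Maximality at $p$ depends only on $F$ modulo $p^4$. It holds unless $F$ is, modulo $p$, a constant times the fourth power of a linear form.

Call $F$ \emph{admissible at $p$} if it is maximal at $p$ and represents $h$ over $\Z_p$. This is a $\Gamma$-invariant congruence condition. Indeed, if $F(v)=h$ and $F'\equiv F$ modulo $p^4h\Z_p$, then $F'(v)/h$ is the fourth power of a $p$-adic unit.

\begin{lemma}\label{adm}
There is an absolute constant $p_0$ such that $F$ is admissible at $p$ in each of the following cases:
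\begin{enumerate}
\item $F\equiv xy^3\pmod p$;
\item $p\mid h$, and $F$ has a simple root in $\mathbb P^1(\mathbb F_p)$;
\item $p\nmid h$, $p>p_0$, and $F$ is not degenerate at $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue as in \cite[\S5]{A}. Maximality is clear in all three cases. In the first two, solubility follows from Hensel's lemma. In the third, the curve $hz^4=F(x,1)$ is absolutely irreducible over $\mathbb F_p$. By Weil's bound it has a point with $z\ne0$. So $F$ takes a value congruent to $h$ modulo $p$, and scaling the vector by a unit gives the value $h$.
\end{proof}

There are $O(p^3)$ degenerate forms modulo $p$. Hence the density of admissible forms is positive for every $p$, and is $1-O(p^{-2})$ for $p\nmid h$.

\begin{lemma}\label{lower}
Let $0<\delta<1/6$ and let $X$ be large. If $0<|h|\le X^{1/6-\delta}$, then $\#\cL_h(X)\gg_{\delta,\eps}Z^{5-\eps}$.
\end{lemma}

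\begin{proof}
Since $w$ is semialgebraic, there is a fixed cube $\mathcal C$ of indefinite forms on which $\cH<1$ and $w\ge1/4$. By \eqref{unity}, each class has at most four members in $Z\mathcal C$.

Impose condition (1) of Lemma \ref{adm} at the primes $p\le p_0$, and condition (2) at the other primes dividing $h$. Products of a linear form and an irreducible cubic show that (2) has density at least $1/4$, once $p_0$ is large. Together these conditions have modulus $O(Z^{1-6\delta})$ and density $\mu\gg_\eps Z^{-\eps}$. They hold for $(1+o(1))\mu\vol(\mathcal C)Z^5$ integral forms in $Z\mathcal C$.

For a prime $p\nmid h$ with $p_0<p\le Z^\delta$, the combined modulus is still $o(Z)$. So a proportion $O(p^{-2})$ of these forms is degenerate at $p$. If $p_0$ is large, such primes remove at most half of the forms. Larger primes remove $O(Z^{5-\delta})$ forms, by Proposition \ref{sieve}. Reducibility removes $O(Z^{9/2+\eps})$, by Proposition \ref{hit} with $a_4$ as the parameter. The remaining forms lie in classes of $\cL_h(X)$, and we may assume $\eps<\delta$.
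\end{proof}

\section{Proofs of the Main Theorems}\label{end}

Let $\cU\subset V_\R$ be a nonempty union of types. Let $\nu_u(F)$ be the number of pairs $\pm v$ of primitive vectors in $\Z^2$ with $|F(v)|\le u$. Define
\begin{equation}\label{Phi}
\Phi_\cU(u)=\int_{F\in\cU,\ \cH(F)<1,\ \nu_u(F)>0}w(F)\,dF,
\end{equation}
and write $\Phi=\Phi_\cU$ when $\cU$ contains all four types. By \eqref{unity}, this is the volume of the region of integration modulo $\Gamma$.

\begin{lemma}\label{shape}
The function $\Phi_\cU$ is continuous, nondecreasing, and constant for $u\ge C_0$. For $0<u\le1$,
$$\Phi_\cU(u)=c_\cU\sqrt u+O(u^2\log(2/u))$$
with $c_\cU>0$. When $\cU$ contains all four types, $c_\cU$ is the constant $c$ of Theorem \ref{count}.
\end{lemma}

\begin{proof}
Monotonicity is clear. Constancy follows from the bound $|F(1,0)|\le C_0$ in Section \ref{red}. Restricting \eqref{Phi} to finitely many $s$ and $v$ gives continuous functions of $u$. By Lemmas \ref{avg} and \ref{small}(1) with $Z=1$, these converge uniformly to $\Phi_\cU$ on $[0,C_0]$.

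For the expansion we use
$$\mathbf 1_{\nu_u>0}\le\nu_u\le\mathbf 1_{\nu_u>0}+\nu_u(\nu_u-1).$$
The integrals against $w$ below are over $F\in\cU$ with $\cH(F)<1$.

The group $\Gamma$ acts transitively on the pairs $\pm v$. The stabilizer of $\pm(1,0)$ contains the translations with index $2$. Unfolding gives
$$\int w\nu_u=\tfrac12\vol\{F\in\cU:\cH(F)<1,\ |a_0|\le u,\ 0\le a_1<4|a_0|\}.$$
A real translation takes $F$ to $a_0f$, where $f=x^4+b_2x^2y^2+b_3xy^3+b_4y^4$. The Jacobian of $(a_2,a_3,a_4)$ with respect to $(b_2,b_3,b_4)$ is $|a_0|^3$. Let $V_\pm$ be the volume of the $f$ with $\pm f\in\cU$ and $\cH(f)<1$. The scaling $b_i\mapsto r^ib_i$ multiplies $\cH$ by $r^{12}$ and volume by $r^9$. So the condition $\cH(f)<|a_0|^{-6}$ gives volume $V_\pm|a_0|^{-9/2}$, and
$$\int w\nu_u=\tfrac12(V_++V_-)\int_0^u4a\cdot a^3\cdot a^{-9/2}\,da=4(V_++V_-)\sqrt u.$$

Two independent primitive vectors can be moved by $\GL_2(\Z)$ to $(1,0)$ and $(k,n)$ with $0\le k<n$. The matrix $n^{-1/2}\big(\begin{smallmatrix}1&k\\0&n\end{smallmatrix}\big)$ preserves both volume and height. Therefore
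$$\int w\nu_u(\nu_u-1)\le\sum_{n\ge1}n\,\omega(u/n^2),\qquad\omega(\eta)=\vol\{\cH<1,\ |a_0|,|a_4|\le\eta\}.$$
It suffices to show that $\omega(\eta)\ll\eta^2\log(2/\eta)$ for $\eta\le1$. This will also show that $V_\pm$ is finite.

Put $b=a_0a_4$, $P=a_1a_3$ and $S=a_1^2a_4+a_0a_3^2$. Then
$$3P=a_2^2+12b-I,\qquad27S=a_2^3-3Ia_2+108ba_2+J.$$
For fixed $a_0,a_2,a_4$ with $b\ne0$, the map $(a_1,a_3)\mapsto(I,J)$ is at most four-to-one. Its Jacobian has absolute value $162|S^2-4bP^2|^{1/2}$. So we must integrate $|S^2-4bP^2|^{-1/2}$ over $|I|<1$, $|J|<2$ and the three fixed coefficients. For large $|a_2|$ the integrand is $O(|a_2|^{-3})$. For bounded $a_2$, integration in $J$ gives $O(1+|\log|bP^2||)$, and integration in $I$ then gives $O(1+|\log|b||)$. Integrating over $|a_0|,|a_4|\le\eta$ proves the bound.
\end{proof}

\begin{prop}\label{general}
Let $\cS\subset V_\Z$ be a $\Gamma$-invariant set defined by congruences modulo $Q$, of density $\mu$. The number of classes in $\cS\cap\cU$ with $\cH(F)<X$ and $\fm(F)\le m$ is
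$$\mu\,\Phi_\cU(m/Z)Z^5+O_{Q,\eps}(Z^{24/5+\eps}),$$
uniformly in $m>0$.
\end{prop}

\begin{proof}
Both the count and the main term are constant for $m\ge C_0Z$, so assume $m\le C_0Z$. Let $\cE$ be the set of $F\in\cU$ with $\cH(F)<X$ and $\nu_m(F)>0$. By Section \ref{red}, we must compare the sum of $w$ over the irreducible forms in $\cS\cap\cE$ with
$$\mu\int_\cE w=\mu\,\Phi_\cU(m/Z)Z^5.$$
By Lemma \ref{avg}, the weights $w_s$ with $s>Z^{1/10}$ contribute $O(Z^{24/5})$ to both. There are $O(\log Z)$ other values of $s$. Fix one.

Let $\cE_s$ be the set of $F\in\cE$ with $|F(v)|\le m$ for some primitive $v$ satisfying $\|v\|_s\le2Z^{1/10}$. If a form has a solution with $\|v\|_s>2Z^{1/10}$, each of its translates has one with $\|v\|_s\ge Z^{1/10}$. Lemmas \ref{avg} and \ref{small} and Proposition \ref{key} give
\begin{equation}\label{tail}
\sum_Fw_s(F)\ll_\eps Z^{24/5+\eps},
\end{equation}
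where $F$ runs over the irreducible integral forms with $\cH(F)<X$ that have a solution with $\|v\|_s>2Z^{1/10}$. The corresponding integral over real forms satisfies the same bound. We may therefore replace $\cE$ by $\cE_s$ in both the sum and the integral.

We may also include reducible forms in the sum. There are $O(Z^4s^4)$ integral forms in $\cB(s)$ with $a_0=0$. There are $O(Z^{9/2+\eps})$ other reducible ones, by Proposition \ref{hit} with $a_4$ as the parameter.

The function $w_s\mathbf 1_{\cE_s}$ is bounded by $1$ and supported in $\cB(s)$. Only $O(Z^{1/5})$ vectors occur in the definition of $\cE_s$. So on each line parallel to a coordinate axis, this function is a step function with $O(Z^{1/5})$ steps. In each residue class modulo $Q$, replace the five summations by integrations, one at a time. Every face of $\cB(s)$ has volume $O(Z^4s^4)$, and every side has length at least $1$. The total error is $O_Q(Z^{1/5}\cdot Z^4s^4)=O_Q(Z^{23/5})$.
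\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Apply Proposition \ref{general} with $\cS=V_\Z$ and all four types, and use Lemma \ref{shape}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\cU$ be the union of the three types that represent $h$ over $\R$. The symmetry $F\mapsto-F$ shows that $\Phi_\cU$ does not depend on the sign of $h$. Put $\Psi=\Phi_\cU/\Phi_\cU(C_0)$. It has the stated properties by Lemma \ref{shape}.

Let $\cS_M$ be the set of forms admissible at every $p\le M$. By Section \ref{local}, its density decreases to some $\mu_h>0$ as $M\to\infty$. Suppose $M>\max(p_0,|h|)$. By Lemma \ref{adm}, a class in $\cS_M\cap\cU$ of height less than $X$ lies in $\cL_h(X)$ unless it is degenerate at some $p>M$. For any $s_0$, the number of these exceptional classes is
$$\big(O(s_0^{-2})+O_{s_0}(1/M)+o(1)\big)Z^5.$$
Here we use Lemma \ref{avg} for $s>s_0$ and Proposition \ref{sieve} for $s\le s_0$.

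Apply Proposition \ref{general} to $\cS_M$, and let $X$, then $M$, then $s_0$ tend to infinity. We find, uniformly in $m$, that
$$\#\{F\in\cL_h(X):\fm(F)\le m\}=\big(\mu_h\Phi_\cU(m/Z)+o(1)\big)Z^5.$$
The case $m=C_0Z$ counts all of $\cL_h(X)$. Dividing proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
We may assume $\delta<1/6$. The lower bound is Lemma \ref{lower}. It remains to show that $O(Z^{24/5+\eps})$ classes of height less than $X$ represent $h$.

Each form in such a class has a solution $v$ with $F(v)=h/k^4$ for some $k^4\mid h$. By Lemma \ref{avg} and \eqref{tail}, we need only consider forms in $\cB(s)$ with $s\le Z^{1/10}$ and $\|v\|_s\le2Z^{1/10}$. For each $s$, these forms lie on $O(Z^{1/5+\eps})$ hyperplanes. Each hyperplane contains $O(Z^4s^4)$ integral points of $\cB(s)$. Their total is $O(Z^{23/5+\eps})$, as required.
\end{proof}

\begin{thebibliography}{99}

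\bibitem{A} S. Akhtari, \emph{A positive proportion of locally soluble quartic Thue equations are globally insoluble}, arXiv:2002.00548.

\bibitem{AB} S. Akhtari and M. Bhargava, \emph{A positive proportion of Thue equations fail the integral Hasse principle}, Amer. J. Math. \textbf{141} (2019), 283--307.

\bibitem{Ben} P. Bengoechea, \emph{Thue equations that simultaneously fail the Hasse principle}, arXiv:2607.05234.

\bibitem{Bh} M. Bhargava, \emph{The geometric sieve and the density of squarefree values of invariant polynomials}, arXiv:1402.0031.

\bibitem{BS} M. Bhargava and A. Shankar, \emph{Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves}, Ann. of Math. \textbf{181} (2015), 191--242.

\bibitem{Bo} E. Bombieri, \emph{On the Thue--Siegel--Dyson theorem}, Acta Math. \textbf{148} (1982), 255--296.

\bibitem{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

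\bibitem{BG} Y. Bugeaud and K. Gy\H ory, \emph{Bounds for the solutions of Thue--Mahler equations and norm form equations}, Acta Arith. \textbf{74} (1996), 273--292.

\bibitem{Ch} G. V. Chudnovsky, \emph{On the method of Thue--Siegel}, Ann. of Math. \textbf{117} (1983), 325--382.

\bibitem{Ek} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. \textbf{40} (1991), 53--59.

\bibitem{Fa} B. Faye, \emph{Thue equations over $\Q$ and imaginary quadratic fields: small solutions, failures of the integral Hasse principle and the $100\%$ conjecture on average}, arXiv:2612.07466.

\bibitem{HB} D. R. Heath-Brown, \emph{Sums and differences of three $k$th powers}, J. Number Theory \textbf{129} (2009), 1579--1594.

\bibitem{JOP} K. Jeong, G. Oh and J. Park, \emph{Counting elliptic curves over $\Q$ by conductor}, arXiv:2612.24983.

\bibitem{Os} C. F. Osgood, \emph{An effective lower bound on the ``Diophantine approximation'' of algebraic functions by rational functions}, Mathematika \textbf{20} (1973), 4--15.

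\bibitem{Sch} W. M. Schmidt, \emph{On Osgood's effective Thue theorem for algebraic functions}, Comm. Pure Appl. Math. \textbf{29} (1976).

\bibitem{W} Y. Walkowiak, \emph{Th\'eor\`eme d'irr\'eductibilit\'e de Hilbert effectif}, Acta Arith. \textbf{116} (2005), 343--362.

\end{thebibliography}

\end{document}
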